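\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{Exm}[Theo]{Example}
\newtheorem{Dfn}[Theo]{Definition}
\newtheorem{Rmk}[Theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Dirichlet eigenfunction, eigenvalue and heat kernel estimates on arbitrary convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To every bounded convex domain $U\subseteq\R^n$ we attach a rectangular box whose dimensions $L_1,\dots,L_n$ are read off from cross-sections of $U$. With constants depending only on $n$, the fundamental gap of $U$ is comparable to $L_1^{-2}$, and the principal Dirichlet eigenfunction $\varphi_U$ is concentrated on this box. This extends Jerison's length scale for planar convex domains to every dimension and answers a question of Beck. On each superlevel set of $\varphi_U$, the Dirichlet heat kernel is comparable for all $t>0$ to $e^{-\lambda_1t-|x-y|^2/4t}/\prod_k\min\{\sqrt t,L_k\}$. We also give matching two-sided bounds for every difference $\lambda_j-\lambda_1$, and we determine which families of convex domains satisfy the uniform Gaussian estimates studied by Chao and Saloff-Coste. The proofs rest on an anisotropic Brunn--Minkowski inequality for the principal eigenvalue, from which we deduce a reverse uncertainty principle for $\varphi_U$.
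\end{abstract}

{\small {\it AMS 2020 subject classifications}: Primary 35P15, 35K08, 35J05; Secondary 52A40, 60J60}

\tableofcontents

\section{Introduction}

\subsection*{Setting and goals}

For a bounded convex domain $U\subseteq\R^n$, write $\lambda_1<\lambda_2\leq\cdots$ for the Dirichlet eigenvalues of $-\Delta$, and set $\lambda=\lambda(U)=\lambda_1$. Let $\varphi=\varphi_U>0$ be the first eigenfunction, with $\|\varphi\|_2=1$ and extended by zero, and let $\mu=\varphi^2dx$. The Dirichlet heat kernel is $p^D_U(t,x,y)$.

Chao and Saloff-Coste \cite{CS} ask which families of thin domains uniformly satisfy Gaussian bounds after the ground state transform. For a convex domain these bounds read
\begin{equation}
\frac{e^{\lambda t}p^D_U(t,x,y)}{\varphi(x)\varphi(y)}\asymp\frac{\exp(-|x-y|^2/ct)}{\sqrt{\mu(B(x,\sqrt t))\,\mu(B(y,\sqrt t))}},\tag{HKE}\label{HKE}
\end{equation}
with possibly different values of $c$ on the two sides. They prove such bounds, along with explicit estimates of $\varphi$ and $\lambda$, for boxes and thin annuli. They also show that (\ref{HKE}) cannot hold uniformly over convex domains, and note that sharp estimates for such families need other methods.

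We treat the class of all bounded convex domains. With constants that depend only on the dimension, we aim to
\begin{enumerate}
\item find the size, shape and position of $\varphi$;
\item estimate $p^D_U$ explicitly, for all times;
\item estimate the rate of convergence to equilibrium $\lambda_2-\lambda_1$, and every $\lambda_j-\lambda_1$;
\item decide when (\ref{HKE}) holds uniformly.
\end{enumerate}

\subsection*{Motivation: boxes and planar convex domains}

A box with sides $L_1\geq\dots\geq L_n$ has
\begin{equation}\label{box}
\lambda_2-\lambda_1\asymp\frac1{L_1^2},\qquad\|\varphi\|_\infty^2\asymp\frac1{L_1\cdots L_n},\qquad\sup_{x,y}p^D_U(t,x,y)\asymp\frac{e^{-\lambda t}}{\prod_k\min\{\sqrt t,L_k\}}.
\end{equation}
By John's lemma every convex domain resembles a box, but that box gives the wrong answers in (\ref{box}). In a triangle of width $1$ and length $N$, for instance, $\varphi$ occupies a length of order $N^{1/3}$ only.

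In the plane the correct length was found by Jerison \cite{J}; see also Grieser and Jerison \cite{GJ}. Place $U$ so that its minimal width is vertical and equal to $1$, and let $h(s)$ be the length of the vertical chord over $s$. Jerison's length is the largest $L$ such that $h\geq1-L^{-2}$ on an interval of length $L$. Beck \cite[Sections 1 and 4]{B2} asks how to construct length scales that control $\varphi$ in higher dimensions. We do this by iterating Jerison's construction, with eigenvalues of sections in place of chord lengths.

\subsection*{Convex domains: the principal eigenfunction and the gap}

Let $F\neq\{0\}$ be a subspace of $\R^n$. For $a\in F$, the \emph{section} of $U$ over $a$ is the interior of $\overline U\cap(a+F^\perp)$ relative to $a+F^\perp$. Put
\[
W_F(a)=\lambda(\text{section of $U$ over }a),\qquad m_F=\min_{a\in F}W_F(a).
\]
The eigenvalue is taken in $a+F^\perp$. It is $+\infty$ for the empty set, and it is $0$ for a point when $F=\R^n$. If $F=\R\theta$ for a unit vector $\theta$, we write $W_\theta(s)=W_F(s\theta)$ and $m_\theta=m_F$.

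\begin{Dfn}\label{flag}
Choose a unit vector $\theta_1$ that maximizes $m_\theta$, and set
\[
L_1=\sup\big\{L>0:\ |\{s:W_{\theta_1}(s)\leq m_{\theta_1}+L^{-2}\}|\geq L\big\}.
\]
Let $U_1$ be a section orthogonal to $\theta_1$ with $\lambda(U_1)=m_{\theta_1}$. Apply the same step to the $(n-1)$-dimensional domain $U_1$ to get $\theta_2,L_2,U_2$, and continue until $U_n$ is a point $o$. The \emph{box of $U$} is $o+R$, where
\[
R=\{z\in\R^n:|z\cdot\theta_k|\leq L_k\text{ for }1\leq k\leq n\}.
\]
\end{Dfn}

The extrema exist (Section \ref{prelim}), and our results hold for any choice of them. Only eigenvalues of sets of dimension less than $n$ enter the definition. In the plane $W_{\theta_1}=\pi^2/h^2$, $L_2$ is the minimal width, and $L_1$ is comparable to Jerison's length.

\begin{Theo}\label{main}
Let $U\subseteq\R^n$ be any bounded convex domain. Then $L_1\gtrsim L_2\gtrsim\dots\gtrsim L_n$, and the following hold, with all constants depending only on $n$.
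\begin{enumerate}
\item[(a)] $\displaystyle\lambda_2-\lambda_1\ \asymp\ \lambda(U)-\max_\theta m_\theta\ \asymp\ L_1^{-2}$.
\item[(b)] $\|\varphi\|_\infty^2\asymp(L_1\cdots L_n)^{-1}$. The set $\{\varphi\geq\frac12\|\varphi\|_\infty\}$ lies in $o+CR$ and contains a translate of $cR$. Moreover,
\begin{equation}\label{decay}
\varphi(x)\lesssim\|\varphi\|_\infty\exp\Big(-c\sum_{k=1}^n\frac{|(x-o)\cdot\theta_k|}{L_k}\Big).
\end{equation}
\item[(c)] For every unit vector $\theta$,
\[
\lambda(U)-m_\theta\ \asymp\ \int_U(\partial_\theta\varphi)^2\,dx\ \asymp\ \sum_{k=1}^n\frac{(\theta\cdot\theta_k)^2}{L_k^2}.
\]
\end{enumerate}
\end{Theo}

\subsection*{Convex domains: heat kernel, higher eigenvalues, and volume doubling}

\begin{Theo}\label{heat}
For every bounded convex domain $U\subseteq\R^n$, all $t>0$ and all $x,y\in U$,
\[
\frac{\varphi(x)\varphi(y)}{\|\varphi\|_\infty^2}\cdot\frac{e^{-\lambda t-|x-y|^2/4t}}{\prod_{k}\min\{\sqrt t,L_k\}}\ \lesssim\ p^D_U(t,x,y)\ \lesssim\ \frac{e^{-\lambda t-|x-y|^2/4t}}{\prod_{k}\min\{\sqrt t,L_k\}}.
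\]
The implied constants depend only on $n$.
\end{Theo}

Thus all three statements in (\ref{box}) hold for every bounded convex domain. The two bounds have the same Gaussian factor, and on $\{\varphi\geq\varepsilon\|\varphi\|_\infty\}$ they agree up to a factor $C\varepsilon^{-2}$.

For the next two results, let $F_k=\operatorname{span}(\theta_1,\dots,\theta_k)$, let $P_k$ be the orthogonal projection onto $F_k$, and write
\[
W_k=W_{F_k},\qquad m_k=m_{F_k},\qquad G_k(E)=\{a\in F_k:W_k(a)\leq m_k+E\}.
\]

\begin{Theo}\label{weyl}
For every bounded convex domain $U\subseteq\R^n$ and every $j\geq2$,
\[
\lambda_j-\lambda_1\ \asymp\ \min_{1\leq k\leq n}\ \inf\big\{E\geq L_k^{-2}:\ E^{k/2}|G_k(E)|\geq j\big\}.
\]
The implied constants depend only on $n$.
\end{Theo}

Since $G_n(E)=\overline U$, the term $k=n$ has the order given by Weyl's law. At energies between $L_k^{-2}$ and $L_{k+1}^{-2}$ above $\lambda_1$, the count is the semiclassical one for the $k$-dimensional operator $-\Delta+W_k$.

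\begin{Theo}\label{criterion}
For a bounded convex domain $U\subseteq\R^n$ the following are equivalent, and the constants in each statement are controlled by $n$ and the constants in any other.
\begin{enumerate}
\item[(i)] $U$ satisfies \textup{(\ref{HKE})}.
\item[(ii)] $\mu(B(x,2r))\leq K\mu(B(x,r))$ for all $x\in\overline U$ and $r>0$.
\item[(iii)] $\lambda(U\cap B(x,r))\leq\lambda(U)+Kr^{-2}$ for all $x\in\overline U$ and $r>0$.
\item[(iv)] $U\subseteq o+KR$, and for all $1\leq k<n$, $x\in\overline U$ and $0<r\leq L_k$ there is $a\in F_k$ with $|a-P_kx|\leq r$ and $W_k(a)\leq m_k+Kr^{-2}$.
\end{enumerate}
\end{Theo}

\begin{Rmk}
We do not determine the rate at which $\varphi$ vanishes at the boundary. Theorem \ref{main} therefore does not give a caricature function on all of $U$ in the sense of \cite{CS}, and the upper bound in Theorem \ref{heat} carries no boundary factor. Thin domains that are not convex are not treated here.
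\end{Rmk}

\subsection*{Historical background}

Brascamp and Lieb \cite{BL} proved that $\varphi$ is log-concave. Andrews and Clutterbuck \cite{AC} proved $\lambda_2-\lambda_1\geq3\pi^2/\operatorname{diam}(U)^2$, and Amato, Bucur and Fragal\`a \cite{ABF} added a term involving the width. These bounds do not give the order of the gap, which is $N^{-2/3}$ for the triangle above.

In the plane, the low eigenvalues and the first eigenfunction are described in \cite{J,GJ}, in several respects more precisely than here. Beck \cite{B1} found two length scales for a class of planar Schr\"odinger operators with convex potentials. In \cite{B2} he proved van den Berg's conjecture in all dimensions by showing that, when the inradius is $1$, the axes of $\{\varphi\geq\frac12\|\varphi\|_\infty\}$ are at least a constant times the cube roots of the axes of $U$. That paper uses the differences $\lambda-m_F$ and proves $\int|\nabla_F\varphi|^2\leq\lambda-m_F$, which bounds the size of the level sets from below. The matching bound from above is the main new point of Theorem \ref{main}.

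Estimates of the form (\ref{HKE}) on inner uniform domains are due to Gyrya and Saloff-Coste \cite{GS} and to Lierl and Saloff-Coste \cite{LS}. They apply to convex domains, with constants that degenerate with the eccentricity. Serafin \cite{Se} obtained bounds with the exact Gaussian factor on $C^{1,1}$ convex domains, for bounded times and with constants depending on the domain. Theorem \ref{weyl} is in the spirit of the phase space counts of Fefferman and Phong \cite{F}.

\subsection*{Proof strategy}

Let $\Sigma$ be the covariance matrix of $\mu$. By log-concavity, $\Sigma$ determines the gap and the level sets of $\varphi$ up to constants. The uncertainty principle states that $\int\nabla\varphi\otimes\nabla\varphi\geq\frac14\Sigma^{-1}$. We prove the reverse inequality up to a constant (Proposition \ref{reverse}). It fails for general log-concave functions, which may drop to zero abruptly.

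The extra input is Proposition \ref{BM}. Following Borell's proof of Brunn--Minkowski inequalities by stochastic control \cite{Bo2}, we average two diffusions driven by the same Brownian motion. Here one of them lives in $U$ and the other in a section, and the noise is shared between them differently in different directions. (Lehec \cite{Le} splits the noise among subspaces to prove Barthe's inequality.) This bounds $\lambda-m_F$ from above in terms of an \emph{arbitrary} test function. We choose one that discards the region where $\varphi$ might drop abruptly, and then work from the shortest axis to the longest, as Beck does in \cite{B2}. The same proposition locates the sections of small eigenvalue, and it supplies the eigenvalue bounds needed for Theorems \ref{weyl} and \ref{criterion}.

\subsection*{Organization of paper}

Examples, notation and quoted results occupy Sections \ref{examples}--\ref{prelim}. Theorem \ref{main} is proved in Sections \ref{secBM}--\ref{secbox}. Theorems \ref{heat}, \ref{weyl} and \ref{criterion} are proved in Sections \ref{secheat}, \ref{secweyl} and \ref{secVD}. The Appendix contains an inequality for Brownian bridges.

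\subsection{Examples}\label{examples}

\begin{Exm}
The proofs use the maximality of $\theta_1$ only through the inequality $\lambda-m_{\theta_1}\leq3\min_\theta(\lambda-m_\theta)$, and likewise at the later steps. If $U$ is symmetric in the coordinate hyperplanes, then $\int\nabla\varphi\otimes\nabla\varphi$ is diagonal, so by (\ref{three}) below the best coordinate direction satisfies this inequality.

Take $U=\{\sum_i|x_i/a_i|^p<1\}$ with $a_1\geq\dots\geq a_n$ and $1\leq p<\infty$. By domain monotonicity we may use $\theta_k=e_k$ and central sections. At step $k<n$ the sections are homothetic, with eigenvalues $m(1-|s/a_k|^p)^{-2/p}$, where $m\asymp a_n^{-2}$. Hence, with constants depending on $n$ and $p$,
\[
L_k\asymp a_k^{p/(p+2)}a_n^{2/(p+2)}.
\]
In particular, uniformly over all ellipsoids and all $t>0$,
\[
\lambda_2-\lambda_1\asymp\frac1{a_1a_n},\qquad\sup_{x,y}p^D_U(t,x,y)\asymp e^{-\lambda t}\prod_{k=1}^n\min\{t,a_ka_n\}^{-1/2}.
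\]
The case $p=1$ gives the cube roots in Beck's theorem.
\end{Exm}

\begin{Exm}
Let $U\subseteq\R^2$ be in Jerison's position, with horizontal projection $(0,N)$. Since $h$ is concave, condition (iv) of Theorem \ref{criterion} reduces to
\[
1-h(s)\leq\frac{K}{\min\{s,N-s\}^2},\qquad0<s<N.
\]
So a family of planar convex domains satisfies (\ref{HKE}) uniformly exactly when its members approach their full width at an inverse square rate from both ends. The thin sectors of \cite{CS} violate this condition.
\end{Exm}

\subsection{Notation}

Unless stated otherwise, $c,C>0$ and the constants in $\lesssim$ and $\asymp$ depend only on $n$. We write $|A|$ for the Lebesgue measure of $A$ in the subspace under consideration. For a subspace $F$, $P_F$ is the orthogonal projection and $\nabla_F=P_F\nabla$. We put
\[
\gamma=\lambda_2-\lambda_1,\qquad\delta_F=\lambda-m_F,\qquad I_F=\int|\nabla_F\varphi|^2,\qquad Q(v)=\int|\nabla v|^2-\lambda\int v^2,
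\]
and we write $\delta_\theta$, $I_\theta$ when $F=\R\theta$. Recall that $Q(g\varphi)=\int|\nabla g|^2d\mu$ for Lipschitz $g$.

The measure $\mu$ has barycenter $\bar x$ and covariance matrix $\Sigma$, with eigenvalues $\ell_1^2\geq\dots\geq\ell_n^2$. The Euclidean norm is $|z|$, and
\[
\|z\|_U=(z\cdot\Sigma^{-1}z)^{1/2}.
\]
The same objects for a section $S$ are written $\gamma(S)$, $\delta_\eta(S)$, $I_\eta(S)$, $\bar x(S)$ and $\|\cdot\|_S$. The lowest Dirichlet eigenvalue of $-\Delta+V$ on $\Omega$ is $\lambda(\Omega,V)$.

\subsection{Preliminaries}\label{prelim}

By \cite{BL}, $\varphi$ is log-concave and $\lambda$ is convex under Minkowski combinations of convex domains. Hence $W_F$ is convex. It is also lower semicontinuous, because the sections over points near $a$ lie in any given neighborhood of $\overline U\cap(a+F^\perp)$. So $m_F$ is attained. A section shrunk slightly towards a point of $U$ stays in $U$ under small rotations. Thus $\theta\mapsto m_\theta$ is upper semicontinuous and attains its maximum.

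We use the following facts about log-concave measures.

\begin{Prop}\label{lc}
Let $\nu=v^2dx$ be a log-concave probability measure on $\R^n$, with $v\geq0$, barycenter $0$ and covariance matrix $A$. Put $\|z\|=(z\cdot A^{-1}z)^{1/2}$.
\begin{enumerate}
\item $\|v\|_\infty^2\asymp(\det A)^{-1/2}$. Also $v(x)\gtrsim\|v\|_\infty$ if $\|x\|\leq\frac19$, and $v(x)\lesssim\|v\|_\infty e^{-c\|x\|}$ for all $x$.
\item $\operatorname{Var}_\nu(g)\lesssim\operatorname{tr}(A)\int|\nabla g|^2d\nu$ for Lipschitz $g$.
\item If $v\in H^1(\R^n)$, then $\|\theta\|^2\leq4\int(\partial_\theta v)^2$ for every $\theta$.
\item If $v(x)^2e^{|x|^2/2t}$ is log-concave, then $A\leq t\,\mathrm{Id}$.
\end{enumerate}
\end{Prop}

The first two claims in item 1 follow from \cite[Theorem 5.14]{LV}. For the third, take $A=\mathrm{Id}$. For small $c$, the convex set $\{v\geq c\|v\|_\infty\}$ contains a fixed ball and has bounded volume. It is therefore bounded, and log-concavity gives exponential decay outside it. Item 2 is in \cite{KLS,Bob}, and item 4 is in \cite{BL}. Item 3 is the Cauchy--Schwarz inequality applied to $\|\theta\|^2=-2\int(x\cdot A^{-1}\theta)\,v\,\partial_\theta v$.

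We also use Borell's lemma \cite{Bo1}. If a log-concave probability measure, possibly carried by an affine subspace, gives mass at least $2/3$ to $\{\|z\|\leq\rho\}$ for some norm, then the mean of $\|z\|^2$ is at most $C\rho^2$.

Item 2 bounds the gap from below, and testing with $\varphi$ times an affine function bounds it from above:
\begin{equation}\label{gapcov}
\gamma\asymp\ell_1^{-2}=\min_{|\theta|=1}\|\theta\|_U^2.
\end{equation}

\section{Proof of main results}

\subsection{An anisotropic Brunn--Minkowski inequality}\label{secBM}

\begin{Prop}\label{BM}
Fix orthonormal coordinates, and let $F$ be spanned by the first $k$ axes, $1\leq k\leq n$. Let $\alpha\in(0,1)$ and $\sigma_1,\dots,\sigma_n>0$. Let $\tau_i=0$ for $i\leq k$ and $\tau_i>0$ for $i>k$, and assume
\[
(1-\alpha)\sigma_i+\alpha\tau_i=1,\qquad1\leq i\leq n.
\]
Let $D,\Omega$ be bounded convex domains in $\R^n$, and let $S$ be a bounded convex domain in a translate of $F^\perp$, with $(1-\alpha)D+\alpha S\subseteq\Omega$. Let $V\in C^\infty(\R^n)$, and let $V_1,V_2$ be bounded Borel functions with
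\[
V((1-\alpha)x+\alpha z)\leq V_1(x)+V_2(z),\qquad x\in D,\ z\in S.
\]
Then for all $v\in H^1_0(D)$ and $\psi\in H^1_0(S)$ of $L^2$-norm one,
\[
\lambda(\Omega,V)\leq\mathcal E+\int_DV_1v^2+\int_SV_2\psi^2,
\]
where
\[
\mathcal E=(1-\alpha)\sum_{i=1}^n\sigma_i^3\int_D(\partial_iv)^2+\alpha\sum_{i>k}\tau_i^3\int_S(\partial_i\psi)^2.
\]
When $k=n$, the set $S$ is a point and $\psi^2$ is the unit mass there.
\end{Prop}

\begin{proof}
Let $\Delta_\sigma=\sum_i\sigma_i^2\partial_i^2$. We may replace $v$ by $|v|$, and the right side is continuous in $H^1$. So we may assume that $v$ is the sum of a nonnegative function in $C_c^\infty(D)$ and a positive multiple of the principal eigenfunction of $\Delta_\sigma$ on $D$. Then $v$ is smooth and positive in $D$, and $J=\Delta_\sigma v/v$ is bounded. We make the same reduction for $\psi$, with $\tau$ in place of $\sigma$.

Let $\xi$ be a standard Brownian motion in $\R^n$. Take $X_0$ and $Z_0$ independent of $\xi$, with densities $v^2$ and $\psi^2$, and solve
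\begin{align*}
dX^i&=2\sigma_i^2\,\partial_i\log v(X)\,dt+\sqrt2\,\sigma_i\,d\xi^i,\\
dZ^i&=2\tau_i^2\,\partial_i\log\psi(Z)\,dt+\sqrt2\,\tau_i\,d\xi^i,
\end{align*}
where $Z^i$ is constant for $i\leq k$. The coefficients are smooth, so there are strong solutions up to the exit times from $D$ and $S$. By Girsanov's theorem on relatively compact subdomains, $X$ has the transition semigroup
\[
g\mapsto v^{-1}e^{t(\Delta_\sigma-J)}(vg),
\]
with Dirichlet conditions on $D$. The operators $e^{t(\Delta_\sigma-J)}$ are symmetric and fix $v$. Hence $X$ never leaves $D$, and $X_t$ has density $v^2$ for every $t$. Likewise $Z_t$ stays in $S$ and has density $\psi^2$.

The process $Y=(1-\alpha)X+\alpha Z$ stays in $\Omega$ and satisfies $dY=2b\,dt+\sqrt2\,d\xi$, where
\[
b^i=(1-\alpha)\sigma_i\cdot\sigma_i\partial_i\log v(X)+\alpha\tau_i\cdot\tau_i\partial_i\log\psi(Z).
\]
The weights $(1-\alpha)\sigma_i$ and $\alpha\tau_i$ add up to one, so convexity of the square gives $\E|b_t|^2\leq\mathcal E$.

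Let $\Omega'\supseteq\overline\Omega$ be a dilate of $\Omega$ about one of its points, and let $e^{-g}$ be the principal eigenfunction of $-\Delta+V$ on $\Omega'$. Then $g$ is smooth near $\overline\Omega$, and
\[
\Delta g+2b\cdot\nabla g=\lambda(\Omega',V)-V+|\nabla g|^2+2b\cdot\nabla g\geq\lambda(\Omega',V)-V-|b|^2.
\]
By It\^o's formula,
\[
\frac{\E g(Y_T)-\E g(Y_0)}T\geq\lambda(\Omega',V)-\int V_1v^2-\int V_2\psi^2-\mathcal E.
\]
The left side tends to $0$ as $T\to\infty$. Finally, by scaling, $\lambda(\Omega',V)\to\lambda(\Omega,V)$ as the dilation factor tends to $1$.
\end{proof}

In all applications but one, $D$ and $\Omega$ lie in $U$, $\psi=\varphi_S$, and $\sigma_i=\tau_i=1$ for $i>k$. Since $\sigma_i=(1-\alpha)^{-1}$ for $i\leq k$, we then have
\begin{equation}\label{energy}
\mathcal E=\lambda+(1-\alpha)Q(v)+\kappa(\alpha)\int|\nabla_Fv|^2+\alpha(\lambda(S)-\lambda),
\end{equation}
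where $\kappa(\alpha)=(1-\alpha)^{-2}-(1-\alpha)$. The function $\kappa$ is convex, with $\kappa(0)=0$, $\kappa'(0)=3$ and $\kappa(\frac12)=\frac72$. Thus $\kappa(\alpha)\leq7\alpha$ for $\alpha\leq\frac12$. Unless a potential is mentioned, we take $V=V_1=V_2=0$.

\begin{Cor}\label{drop}
For every subspace $F\neq\{0\}$ and every $v\in H^1_0(U)$,
\begin{align}
\int|\nabla_Fv|^2+\int\big(W_F(P_Fx)-m_F\big)v^2&\leq Q(v)+\delta_F\int v^2,\label{slice}\\
\delta_F\int v^2&\leq Q(v)+7\int|\nabla_Fv|^2.\label{key}
\end{align}
Moreover,
\begin{equation}\label{three}
I_F\leq\delta_F\leq3I_F.
\end{equation}
\end{Cor}

\begin{proof}
As in \cite{B2}, the variational formula on each section gives $\int|\nabla_{F^\perp}v|^2\geq\int W_F(P_Fx)v^2$, which is (\ref{slice}). With $v=\varphi$ it yields $I_F\leq\delta_F$.

Now let $S$ be a section with $\lambda(S)=m_F$, and let $D=\Omega=U$. For $\|v\|_2=1$, Proposition \ref{BM} and (\ref{energy}) give
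\[
\alpha\delta_F\leq(1-\alpha)Q(v)+\kappa(\alpha)\int|\nabla_Fv|^2.
\]
The choice $\alpha=\frac12$ is (\ref{key}). Taking $v=\varphi$ and $\alpha\to0$ gives $\delta_F\leq3I_F$.
\end{proof}

\subsection{The reverse uncertainty principle}

\begin{Prop}\label{reverse}
For every unit vector $\theta$ we have $\delta_\theta\asymp I_\theta\asymp\|\theta\|_U^2$. Consequently $\gamma\asymp\min_\theta\delta_\theta\asymp\min_\theta I_\theta$.
\end{Prop}

\begin{proof}
By (\ref{three}), (\ref{gapcov}) and Proposition \ref{lc}(3), it is enough to prove $I_\theta\lesssim\|\theta\|_U^2$. Choose coordinates with $\bar x=0$ and $\Sigma=\operatorname{diag}(\ell_1^2,\dots,\ell_n^2)$, and put $A_j=\ell_j^2\delta_{e_j}$. Since $I_\theta\leq n\sum_j\theta_j^2\delta_{e_j}$, we must show that $A_j\lesssim1$ for all $j$.

Integration by parts gives $\int(\partial_j(x_j\varphi))^2=\int(x_j\partial_j\varphi)^2$. Also $Q(x_j\varphi)=1$. So (\ref{slice}), with $F=\R e_j$ and $v=x_j\varphi$, gives
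\begin{equation}\label{moment}
\int(x_j\partial_j\varphi)^2\leq1+A_j.
\end{equation}

Fix $k$. Write $x'=(x_1,\dots,x_k,0,\dots,0)$ and $\chi(x)=(1-18\|x'\|_U)_+$. Since $\ell_1\geq\dots\geq\ell_k$, we have $|\nabla\chi|\leq18/\ell_k$. By Proposition \ref{lc}(1), $\int\chi^2d\mu\gtrsim1$.

Suppose $x\in U$ and $\chi(x)>0$. The points $z^\pm=x'\pm\frac{\ell_k}{18}e_k$ satisfy $\|z^\pm\|_U\leq\frac19$, so $\varphi(z^\pm)\gtrsim\|\varphi\|_\infty$. As $f=-\log\varphi$ is convex,
\[
\pm\frac{\ell_k}{18}\,\partial_kf(x)-\sum_{j>k}x_j\partial_jf(x)=\nabla f(x)\cdot(z^\pm-x)\leq f(z^\pm)-f(x)\leq C.
\]
Multiplying by $\varphi(x)$, we find
\[
\ell_k|\partial_k\varphi|\lesssim\varphi+\sum_{j>k}|x_j\partial_j\varphi|\qquad\text{on }U\cap\{\chi>0\}.
\]
Apply (\ref{key}) with $F=\R e_k$ and $v=\chi\varphi$, and then use (\ref{moment}):
\[
A_k\lesssim\ell_k^2\int|\nabla\chi|^2d\mu+\ell_k^2\int\chi^2(\partial_k\varphi)^2\lesssim1+\sum_{j>k}A_j.
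\]
Downward induction from $k=n$ finishes the proof.
\end{proof}

\subsection{Identification of the box}\label{secbox}

We first show that a section of small eigenvalue, orthogonal to a long direction, has its ground state where $\varphi$ is concentrated.

\begin{Lemma}\label{location}
Let $n\geq2$ and $A\geq1$. Let $\theta$ be a unit vector with $\delta_\theta\leq A\gamma$, and let $S$ be a section orthogonal to $\theta$ with $\lambda(S)\leq\lambda+A\gamma$. Then
\[
\int_S\|z-\bar x\|_U^2\,\varphi_S(z)^2\,dz\lesssim A^2.
\]
\end{Lemma}

\begin{proof}
Assume $\bar x=0$. Put $\rho=10\sqrt n$ and $H=\{\|x\|_U\leq\rho\}$. Markov's inequality gives $\mu(H^c)\leq\frac1{100}$. Choose a smooth $V$ with $0\leq V\leq\gamma$ that equals $\gamma$ on $H$ and vanishes where $\|x\|_U\geq2\rho$.

Let $w\in H^1_0(U)$ have norm one, and put $p=\int_Hw^2$. Then $|\langle w,\varphi\rangle|\leq\sqrt p+\frac1{10}$, so
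\[
Q(w)+\int Vw^2\geq\gamma\big(1-\langle w,\varphi\rangle^2\big)+\gamma p\geq0.79\,\gamma.
\]
Thus $\lambda(U,V)\geq\lambda+0.79\,\gamma$.

Let $\alpha=1/(80A)$ and $H'=\{\|z\|_U\leq3\rho/\alpha\}$. If $x\in H$ and $z\notin H'$, then $V((1-\alpha)x+\alpha z)=0$. So Proposition \ref{BM} applies with $D=\Omega=U$, $v=\varphi$, $V_1=\gamma\mathbf 1_{H^c}$ and $V_2=\gamma\mathbf 1_{H'}$. By (\ref{energy}), $\mathcal E\leq\lambda+8A\alpha\gamma=\lambda+\gamma/10$. Therefore
\[
\int_{S\cap H'}\varphi_S^2\geq0.79-0.1-0.01>\tfrac23,
\]
and Borell's lemma gives the claim.
\end{proof}

\begin{Prop}\label{norms}
We have $\|z\|_U\asymp\sum_k|z\cdot\theta_k|/L_k$ for all $z\in\R^n$, and $\|o-\bar x\|_U\lesssim1$. Also $L_1\asymp\ell_1$.
\end{Prop}

\begin{proof}
We argue by induction on $n$. For $n=1$, $U$ is an interval of length $L_1$ and the claims are clear. Let $n\geq2$ and $\theta=\theta_1$. By Proposition \ref{reverse} and the choice of $\theta$,
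\begin{equation}\label{long}
\delta_\theta\asymp\|\theta\|_U^2\asymp\ell_1^{-2}\asymp\gamma.
\end{equation}

\emph{Step 1: $L_1\gtrsim\ell_1$.} By (\ref{slice}), $\int(W_\theta(x\cdot\theta)-m_\theta)\,d\mu\leq\delta_\theta$. So the law of $x\cdot\theta$ under $\mu$ gives mass at least $\frac12$ to the interval $\{W_\theta\leq m_\theta+2\delta_\theta\}$. The density of this law is at most $\frac12\int|\partial_\theta(\varphi^2)|\leq I_\theta^{1/2}\leq\delta_\theta^{1/2}$. The interval therefore has length at least $\frac12\delta_\theta^{-1/2}$, and it follows that $L_1\geq\frac12\delta_\theta^{-1/2}$.

\emph{Step 2: $L_1\lesssim\ell_1$.} Suppose $W_\theta(s)\leq m_\theta+\ell_1^{-2}$. By (\ref{long}), Lemma \ref{location} applies to the section over $s\theta$ with $A\lesssim1$. That section thus contains a point $z$ with $\|z-\bar x\|_U\lesssim1$, and so $|s-\bar x\cdot\theta|\lesssim\ell_1$. Hence $|\{W_\theta\leq m_\theta+L^{-2}\}|\lesssim\ell_1$ for every $L\geq\ell_1$, which gives $L_1\lesssim\ell_1$.

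\emph{Step 3: comparison with $S=U_1$.} Lemma \ref{location} gives
\[
\|\bar x(S)-\bar x\|_U^2+\int_S\|z-\bar x(S)\|_U^2\,\varphi_S^2\,dz\lesssim1.
\]
The integral equals $\sum_i\|\eta_i\|_U^2$ for any basis $(\eta_i)$ of $\theta^\perp$ that is orthonormal for $\|\cdot\|_S$. Hence $\|\eta\|_U\lesssim\|\eta\|_S$ on $\theta^\perp$.

For the converse, let $\eta\perp\theta$ be a unit vector and let $F=\operatorname{span}(\theta,\eta)$. The sections of $S$ orthogonal to $\eta$ are among the sections of $U$ orthogonal to $F$, and $\lambda(S)\leq\lambda$. So $\delta_\eta(S)\leq\delta_F$. By Proposition \ref{reverse}, (\ref{three}) and (\ref{long}),
\[
\|\eta\|_S^2\lesssim\delta_\eta(S)\leq3(I_\theta+I_\eta)\lesssim\ell_1^{-2}+\|\eta\|_U^2\lesssim\|\eta\|_U^2.
\]

\emph{Step 4.} Write $z=s\theta+\eta$ with $\eta\perp\theta$. Then $|s|/\ell_1\leq\|z\|_U$, and $\|s\theta\|_U\lesssim|s|/\ell_1$ by (\ref{long}). The triangle inequality and the previous steps give
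\[
\|z\|_U\asymp\frac{|s|}{\ell_1}+\|\eta\|_U\asymp\frac{|s|}{L_1}+\|\eta\|_S.
\]
Also $\|o-\bar x\|_U\lesssim\|o-\bar x(S)\|_S+1$. The induction hypothesis for $S$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $L_2^{-1}\asymp\|\theta_2\|_U\geq\ell_1^{-1}\asymp L_1^{-1}$. The same argument in $U_{k-1}$ gives $L_{k+1}\lesssim L_k$. Parts (a) and (c) follow from (\ref{gapcov}) and Propositions \ref{reverse} and \ref{norms}.

Proposition \ref{norms} also gives $\det\Sigma\asymp(L_1\cdots L_n)^2$. Proposition \ref{lc}(1) then yields the size of $\|\varphi\|_\infty$, the bound (\ref{decay}), and the inclusion in $o+CR$. Finally, contract the ellipsoid $\{\|x-\bar x\|_U\leq\frac19\}$ towards a maximum point of $\varphi$ by a small factor depending on $n$. By log-concavity, $\varphi\geq\frac12\|\varphi\|_\infty$ on the image, which contains a translate of $cR$.
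\end{proof}

By (\ref{three}) and Theorem \ref{main}(c), we also have
\begin{equation}\label{deltak}
\lambda-m_k\asymp I_{F_k}\asymp L_k^{-2},\qquad1\leq k\leq n.
\end{equation}

\subsection{Dirichlet heat kernel estimates}\label{secheat}

\begin{proof}[Proof of Theorem \ref{heat}]
Put $\omega(t)=\prod_k\min\{\sqrt t,L_k\}$ and $q_t(x,y)=e^{\lambda t}p^D_U(t,x,y)$. Fix $x\in U$ and let $u(t)=q_t(x,x)$. By Lemma \ref{bridge} in the Appendix, it suffices to show that
\[
\frac{\varphi(x)^2}{\|\varphi\|_\infty^2\,\omega(t)}\lesssim u(t)\lesssim\frac1{\omega(t)}.
\]

\emph{Upper bound.} The eigenfunction expansion shows that $u$ is nonincreasing and log-convex. Let $\rho=u(t)/u(2t)\geq1$ and $v=q_t(x,\cdot)\in H^1_0(U)$. Then
\[
\|v\|_\infty\geq u(t),\qquad\|v\|_2^2=u(2t),\qquad\frac{Q(v)}{\|v\|_2^2}=-(\log u)'(2t)\leq\frac{\log\rho}t.
\]
The function $v$ is log-concave by Lemma \ref{bridge}. Apply Proposition \ref{lc}(1) and (3) to $v/\|v\|_2$, and use Hadamard's inequality $\det A^{-1}\leq\prod_k\theta_k\cdot A^{-1}\theta_k$. Together with (\ref{slice}) and $\delta_{\theta_k}\asymp L_k^{-2}$, this gives
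\[
\rho\,u(t)\leq\frac{\|v\|_\infty^2}{\|v\|_2^2}\lesssim\prod_{k=1}^n\frac{\|\partial_{\theta_k}v\|_2}{\|v\|_2}\lesssim\prod_{k=1}^n\Big(\frac{\log\rho}t+\frac1{L_k^2}\Big)^{1/2}\leq\frac{(1+\log\rho)^{n/2}}{\omega(t)}.
\]
Since $(1+\log\rho)^{n/2}\lesssim\rho$, the upper bound follows.

\emph{Lower bound.} The function $z\mapsto q_{t/2}(x,z)\varphi(z)/\varphi(x)$ is a probability density. By Lemma \ref{bridge}, it is the product of $e^{-|z-x|^2/2t}$ and a log-concave function. By Proposition \ref{lc}(4) and Markov's inequality, it gives mass at least $\frac12$ to some ball $B$ of radius $\sqrt{2nt}$. Hence
\[
\varphi(x)^2\leq4\Big(\int_Bq_{t/2}(x,z)\varphi(z)\,dz\Big)^2\leq4\,u(t)\,\mu(B).
\]
Integrating the square of (\ref{decay}) one coordinate at a time gives $\mu(B)\lesssim\|\varphi\|_\infty^2\,\omega(t)$.
\end{proof}

\subsection{Higher eigenvalues}\label{secweyl}

Write $N_k(E)=E^{k/2}|G_k(E)|$. Since $W_k$ is convex, for $A\geq1$ we have
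\begin{equation}\label{scaling}
A^{k/2}N_k(E)\leq N_k(AE)\leq A^{3k/2}N_k(E).
\end{equation}

\begin{Lemma}\label{onemode}
There is $c_1\in(0,1)$, depending only on $n$, with the following property. If $k<n$ and $L_k^{-2}\leq E\leq c_1L_{k+1}^{-2}$, then each section $S$ orthogonal to $F_k$ has at most one eigenvalue below $\lambda+2E$.
\end{Lemma}

\begin{proof}
We may assume $\lambda(S)<\lambda+2E$. Let $\eta\perp F_k$ be a unit vector, and take it as the $(k+1)$st axis. Apply Proposition \ref{BM} with $D=\Omega=U$, $v=\varphi$, $\psi=\varphi_S$, $\alpha=\frac12$, and
\[
\sigma=(2,\dots,2,\tfrac12,1,\dots,1),\qquad\tau=(0,\dots,0,\tfrac32,1,\dots,1).
\]
This gives
\[
2\lambda\leq\Big(\lambda+7I_{F_k}-\tfrac78I_\eta\Big)+\Big(\lambda(S)+\tfrac{19}8I_\eta(S)\Big).
\]
Here $I_\eta\gtrsim L_{k+1}^{-2}$ by Theorem \ref{main}, and $I_{F_k}\lesssim E$ by (\ref{deltak}). For small $c_1$ we obtain $I_\eta(S)\gtrsim L_{k+1}^{-2}$ for every $\eta$. Proposition \ref{reverse}, applied to $S$, gives $\gamma(S)\geq cL_{k+1}^{-2}\geq cE/c_1$. Thus
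\[
\lambda_2(S)\geq m_k+\gamma(S)\geq\lambda-CE+cE/c_1\geq\lambda+2E
\]
if $c_1$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
\emph{Upper bound.} Suppose $E\geq L_k^{-2}$ and $N_k(E)\geq j$. We show that $\lambda_j-\lambda\lesssim E$. Put $r=\frac12E^{-1/2}$. A ball of radius $r$ in $F_k$ has volume at most $E^{-k/2}$, so $G_k(E)$ contains points $a_1,\dots,a_j$ at mutual distances at least $r$. Let $S_i$ be the section over $a_i$.

Let $\chi(a)=(r/2-|a|)_+$ on $F_k$, and put $v_a(x)=\chi(P_kx-a)\varphi(x)$. Then
\[
\int_{F_k}Q(v_a)\,da=\int_{F_k}|\nabla\chi|^2\lesssim E\int_{F_k}\chi^2=E\int_{F_k}\|v_a\|_2^2\,da.
\]
So for some $a_0$, the convex domain $D=\{x\in U:|P_kx-a_0|<r/2\}$ carries a function $v\in H^1_0(D)$ of norm one with $Q(v)\lesssim E$. By (\ref{slice}) and (\ref{deltak}), $\int|\nabla_{F_k}v|^2\lesssim E$.

The domains $\Omega_i=\frac12(D+S_i)\subseteq U$ are disjoint, because $P_k\Omega_i$ lies in the open ball of radius $r/4$ about $\frac12(a_0+a_i)$. Proposition \ref{BM} and (\ref{energy}) with $\alpha=\frac12$ give $\lambda(\Omega_i)\leq\lambda+CE$. The min-max principle yields $\lambda_j\leq\lambda+CE$.

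\emph{Lower bound.} Start with $k=1$ and $E=\max\{\lambda_j-\lambda,L_1^{-2}\}$. As long as $k<n$ and $E>c_1L_{k+1}^{-2}$, replace $E$ by $\max\{E,L_{k+1}^{-2}\}$ and $k$ by $k+1$. Each replacement multiplies $E$ by at most $1/c_1$. By Theorem \ref{main}(a), we end with
\[
\lambda_j-\lambda\leq E\lesssim\lambda_j-\lambda,\qquad E\geq L_k^{-2},
\]
and either $k=n$ or Lemma \ref{onemode} applies. By (\ref{scaling}), it suffices to prove $j\lesssim N_k(E)$.

Let $G=\{W_k<\lambda+2E\}$. By (\ref{deltak}) and (\ref{scaling}), $E^{k/2}|G|\lesssim N_k(E)$. Identify $L^2(\R^n)$ with $L^2(F_k;L^2(F_k^\perp))$. Let $\Pi$ be the orthogonal projection that acts over $a\in G$ as the rank one projection onto the ground state of the section, and as zero over $a\notin G$. These ground states depend continuously on $a$ in the interior of $G$. If $k=n$, then $\Pi$ is multiplication by $\mathbf 1_{\overline U}$.

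Let $w$ be one of $j$ orthonormal eigenfunctions of $U$ belonging to $\lambda_1,\dots,\lambda_j$. By Lemma \ref{onemode}, and trivially if $k=n$,
\[
\lambda+E\geq\int|\nabla_{F_k^\perp}w|^2\geq m_k\|\Pi w\|_2^2+(\lambda+2E)\big(1-\|\Pi w\|_2^2\big).
\]
Hence $\|\Pi w\|_2^2\geq E/(\lambda-m_k+2E)\gtrsim1$.

Let $T$ be the Fourier projection onto frequencies of length at most $M\sqrt E$ in the $F_k$ variables. By (\ref{slice}), $\int|\nabla_{F_k}w|^2\lesssim E$, so $\|w-Tw\|_2\lesssim1/M$. For a large $M$ depending only on $n$, we get $\|\Pi Tw\|_2\gtrsim1$. Summing over the $j$ eigenfunctions shows that $j\lesssim\|\Pi T\|_{\mathrm{HS}}^2$, where the norm is the Hilbert--Schmidt norm.

Finally, $T$ is convolution in $F_k$ with a kernel whose squared $L^2$-norm is at most $CE^{k/2}$, and $\Pi$ has rank one over each point of $G$. Therefore $\|\Pi T\|_{\mathrm{HS}}^2\lesssim E^{k/2}|G|\lesssim N_k(E)$.
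\end{proof}

\subsection{Volume doubling with respect to the measure \texorpdfstring{$\varphi_U^2$}{phi squared}}\label{secVD}

\begin{proof}[Proof of Theorem \ref{criterion}]
In this proof constants may also depend on $K$.

\emph{(i)$\Leftrightarrow$(ii).} The restriction of $\mu$ to a ball is log-concave, so Proposition \ref{lc}(2) gives the scale-invariant Poincar\'e inequality on every ball. The claim is then the theorem of Grigor'yan, Saloff-Coste and Sturm that (\ref{HKE}) is equivalent to doubling together with these Poincar\'e inequalities; see \cite{St} and \cite{GS,LS}.

\emph{(ii)$\Rightarrow$(iii).} Let $g(z)=(r-|z-x|)_+$. Then $Q(g\varphi)=\mu(B(x,r))$ and $\|g\varphi\|_2^2\geq\frac14r^2\mu(B(x,r/2))$. So (iii) holds with constant $4K$.

\emph{(iii)$\Rightarrow$(ii).} Let $M(x,r)=\sup_{B(x,r)}\varphi$. We claim that
\begin{equation}\label{carleson}
M(x,4r)\lesssim M(x,r),\qquad x\in\overline U,\ r>0.
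\end{equation}
Take $y\in U\cap B(x,4r)$ and put $T=\log(\varphi(y)/M(x,r))$. By log-concavity,
\[
-(z-y)\cdot\nabla\log\varphi(z)\geq T\qquad\text{for }z\in U\cap B(x,r).
\]
For $g\in C_c^\infty(U\cap B(x,r))$ with $\int g^2d\mu=1$, integration by parts gives
\[
2T\leq-\int g^2\,(z-y)\cdot\nabla(\varphi^2)\,dz=n+2\int g\,(z-y)\cdot\nabla g\,d\mu\leq n+10r\,Q(g\varphi)^{1/2}.
\]
Taking the infimum over $g$, we get $2T\leq n+10\sqrt K$, which proves (\ref{carleson}).

Now choose $y\in B(x,r/2)$ with $\varphi(y)\gtrsim M(x,2r)$. The map $z\mapsto\frac45y+\frac15z$ sends $B(x,2r)$ into $B(x,r)$. For $z\in B(x,2r)$,
\[
\varphi(\tfrac45y+\tfrac15z)\geq\varphi(y)^{4/5}\varphi(z)^{1/5}\gtrsim\varphi(z).
\]
A change of variables gives (ii).

\emph{(iii)$\Rightarrow$(iv).} Apply (\ref{slice}) with $F=F_k$ to the ground state of $U\cap B(x,r)$. With (\ref{deltak}), this gives the second condition in (iv).

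For the first, take $\bar x=0$. We show by induction on $k$ that $|x\cdot\theta_k|\lesssim L_k$ on $U$, which suffices by Proposition \ref{norms}. Put $P_0=0$. By the induction hypothesis, there is $\varepsilon\in(0,1]$ with $\varepsilon\gtrsim1$ such that $\|\varepsilon P_{k-1}x\|_U\leq\frac19$ for all $x\in U$. Fix $x\in U$, and let $y=\varepsilon x\in U$ and $d=|y-P_{k-1}y|$. If $d>0$, then (\ref{carleson}) and Proposition \ref{lc}(1) give
\[
M(y,d/2)\gtrsim M(y,2d)\geq\varphi(P_{k-1}y)\gtrsim\|\varphi\|_\infty.
\]
Every $z\in B(y,d/2)$ has $|z-P_{k-1}z|\geq d/2$, and hence $\|z\|_U\gtrsim d/L_k$. The exponential decay of $\varphi$ forces $d\lesssim L_k$. Thus $|x\cdot\theta_k|\leq d/\varepsilon\lesssim L_k$.

\emph{(iv)$\Rightarrow$(iii).} Fix $x\in\overline U$. Put $e(\rho)=\lambda(U\cap B(x,\rho))-\lambda$ and $L_{n+1}=0$. We show by induction on $k=1,\dots,n+1$ that, for some $C_k\lesssim1$,
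\[
e(\rho)\lesssim\rho^{-2}\qquad\text{for all }\rho>C_kL_k.
\]
The case $k=n+1$ is (iii). For $k=1$ we have $e(\rho)=0$ if $C_1$ is large, since $U\subseteq o+KR$.

Assume the claim for some $k\leq n$. Let $D=U\cap B(x,2C_kL_k)$ and $v=\varphi_D$. Then $Q(v)\lesssim L_k^{-2}$, and so $\int|\nabla_{F_k}v|^2\lesssim L_k^{-2}$ by (\ref{slice}) and (\ref{deltak}).

Let $L_{k+1}<r\leq L_k$. Take for $S$ the section over the point $a$ given by (iv), or $S=\{x\}$ if $k=n$. Then $\lambda(S)\leq\lambda+Kr^{-2}$. Since $U\subseteq o+KR$, the width of $U$ in each direction $\theta_i$ with $i>k$ is at most $Cr$, so $S\subseteq B(x,Cr)$. With $1-\alpha=r/(2L_k)$, we therefore have
\[
(1-\alpha)D+\alpha S\subseteq U\cap B(x,C_{k+1}r)
\]
for a suitable $C_{k+1}\geq C_k$. As $\kappa(\alpha)\leq4L_k^2/r^2$, Proposition \ref{BM} and (\ref{energy}) give $e(C_{k+1}r)\lesssim r^{-2}$. This covers $C_{k+1}L_{k+1}<\rho\leq C_{k+1}L_k$, and the induction hypothesis covers larger $\rho$.
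\end{proof}

\section{Appendix}

\subsection{An inequality for Brownian bridges in convex domains}

\begin{Lemma}\label{bridge}
Let $U$ be a convex domain and $t>0$. The function
\[
\beta(x,y)=(4\pi t)^{n/2}e^{|x-y|^2/4t}\,p^D_U(t,x,y)
\]
is log-concave on $U\times U$, and
\[
\sqrt{\beta(x,x)\,\beta(y,y)}\leq\beta(x,y)\leq\beta\Big(\frac{x+y}2,\frac{x+y}2\Big).
\]
\end{Lemma}

\begin{proof}
Let $\xi$ be a standard Brownian motion. Then $\zeta_s=\sqrt2(t-s)\int_0^s(t-r)^{-1}d\xi_r$ is the bridge from $0$ to $0$ for the generator $\Delta$. Put $a(s)=s/t$. The number $\beta(x,y)$ is the probability that the path $(1-a)x+ay+\zeta$ stays in $U$. This condition is convex in $(x,y,\zeta)$, so $\beta$ is log-concave by Pr\'ekopa's theorem, as in \cite{BL}. Since $\beta(x,y)=\beta(y,x)$, the upper bound follows.

For the lower bound we use the Bou\'e--Dupuis formula \cite{BD}. For a bounded Borel functional $\Phi$,
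\[
-\log\E e^{-\Phi(\xi)}=\inf_u\E\Big[\Phi\Big(\xi+\int_0^\cdot u\Big)+\frac12\int_0^t|u|^2\Big],
\]
where $u$ ranges over progressively measurable processes with $\E\int_0^t|u|^2<\infty$. This shift of $\xi$ moves $\zeta$ by $h_s=\sqrt2(t-s)\int_0^s(t-r)^{-1}u_r\,dr$. By Hardy's inequality, $u\mapsto h$ is a bijection from $L^2(0,t)$ onto $H^1_0(0,t)$, with inverse $\sqrt2\,u=h'+h/(t-s)$ and with $2\int|u|^2=\int|h'|^2$. Both the map and its inverse preserve adaptedness. Hence
\begin{equation}\label{BDbridge}
-\log\E e^{-\Phi(\zeta)}=\inf_h\E\Big[\Phi(\zeta+h)+\frac14\int_0^t|h'|^2\Big],
\end{equation}
where $h$ is adapted and has paths in $H^1_0(0,t)$.

Let $\Phi_{xy}(\zeta)$ be $1$ if $(1-a)x+ay+\zeta$ leaves $U$, and $0$ otherwise. Given two shifts $h_1,h_2$, set
\[
g_1=(1-a)h_1+ah_2,\qquad g_2=ah_1+(1-a)h_2.
\]
If $x+\zeta+h_1$ and $y+\zeta+h_2$ stay in $U$, so do their combinations with weights $a$ and $1-a$. Thus
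\[
\Phi_{xy}(\zeta+g_1)+\Phi_{yx}(\zeta+g_2)\leq2\Phi_{xx}(\zeta+h_1)+2\Phi_{yy}(\zeta+h_2).
\]
Next, $g_1+g_2=h_1+h_2$ and $g_1-g_2=wd$, where $w=1-2a$ and $d=h_1-h_2$. Since $w$ is affine, $|w|\leq1$, and $d$ vanishes at both endpoints,
\[
\int_0^t|(wd)'|^2=\int_0^tw^2|d'|^2+\int_0^t\big(ww'|d|^2\big)'\leq\int_0^t|d'|^2.
\]
Therefore $\int(|g_1'|^2+|g_2'|^2)\leq\int(|h_1'|^2+|h_2'|^2)$. By (\ref{BDbridge}), for every $N>0$,
\[
\E e^{-N\Phi_{xy}(\zeta)}\;\E e^{-N\Phi_{yx}(\zeta)}\geq\E e^{-2N\Phi_{xx}(\zeta)}\;\E e^{-2N\Phi_{yy}(\zeta)}.
\]
Letting $N\to\infty$ gives $\beta(x,y)^2\geq\beta(x,x)\beta(y,y)$.
\end{proof}

\end{document}
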